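\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\numberwithin{equation}{section}
\newcommand{\bA}{\mathbb A}\newcommand{\bF}{\mathbb F}\newcommand{\bL}{\mathbb L}
\newcommand{\bM}{\mathbb M}\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}\newcommand{\cU}{\mathcal U}\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
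\newcommand{\GL}{\mathrm{GL}}\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ho}{\widehat\otimes}

\begin{document}
\title{Hida families and the spectral Eisenstein sheaf}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the ordinary part of the local-global formula of the categorical $p$-adic Langlands programme for definite unitary groups of any rank, at minimal level and under Taylor--Wiles hypotheses: Hida's module of ordinary forms is the pullback of the spectral Eisenstein sheaf along the derived global-to-local map. Nothing is assumed about genericity or ramification at $p$. The formula is exact when the local residual representations are semisimple, and holds up to a $2$-torsion line bundle in general. We deduce that the Eisenstein sheaf is concentrated in degree $0$ and Cohen--Macaulay, for every $p$-adic field with $p$ odd. We also determine exactly when mod $p$ multiplicity one holds for these ordinary forms.
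\end{abstract}

\tableofcontents

\section{Introduction}

The categorical $p$-adic Langlands programme makes a local and a global prediction, see \cite{EGH22} and \cite{Zhu20}. Locally, a smooth representation of $\GL_n(K)$ should determine a complex of sheaves on the Emerton--Gee stack of \cite{EG23}. Globally, the cohomology of arithmetic groups should be obtained by pulling these complexes back to the derived stack of global Galois representations. The target of this global-to-local map is now well understood. Its versal rings are complete intersections \cite{BIP23}, and Min \cite{Min23}, with the global-to-local map in view, proved that its natural derived enhancement is classical.

The predicted formula itself is much less accessible. The local functor exists for $\GL_2(\bQ_p)$ \cite{DEG26}, but is conjectural in general. However, its value on the universal principal series is expected to be an explicit object, the spectral Eisenstein sheaf. So the ordinary part of the formula can be stated unconditionally, in every rank and over every $p$-adic field. This is the part that we prove here.

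We begin by describing the sheaf. Let $p$ be odd, let $K/\bQ_p$ have degree $f$, and let $\bar\rho:G_K\to\GL_n(\bF)$ be continuous. Its framed deformation ring $R_{\bar\rho}$ is a versal ring of the Emerton--Gee stack, and we always work over these rings. Let $\bar\chi=(\bar\chi_1,\dots,\bar\chi_n)$ be a tuple of characters $G_K\to\bF^\times$, with universal deformation $(\chi_1,\dots,\chi_n)$ over a ring $\Lambda$. Let $\Fl$ be the variety of full flags $V_\bullet$ in rank $n$, and let
\[
Y\subset\Fl\times\Spec(R_{\bar\rho}\ho\Lambda)
\]
be the closed subscheme where $V_\bullet$ is $G_K$-stable and $G_K$ acts on $V_i/V_{i-1}$ by $\chi_i$. We put
\[
\cL=\bigotimes_{i=1}^{n-1}(\det V_i)^{-f},\qquad \Eis_{\bar\rho,\bar\chi}=R\Gamma(Y,\cL).
\]
We always assume that $Y$ is non-empty. The following condition will play a role:
\begin{equation}\label{star}
\text{$\bar\rho$ is semisimple, or equal characters in $\bar\chi$ occupy consecutive positions.}\tag{$*$}
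\end{equation}
It covers the closed points of the Emerton--Gee stack, which are the semisimple representations. It also holds whenever the $\bar\chi_i$ are all distinct or all equal.

Now let $\bar r$ be an $n$-dimensional automorphic residual representation of a CM field, satisfying the hypotheses of Subsection \ref{setup}. For each $v\mid p$, choose a tuple $\bar\chi_v$ for the local representation $\bar r_v$. Let $R^{\loc}$, $Y$, $\cL$ now denote the products of the local objects. Let $\cR$ be the derived global deformation ring, with no condition at $p$, and let $\bM$ be the dual of Hida's space of ordinary forms on the definite unitary group, localised at $(\bar r,\bar\chi)$.

\begin{thm}[Theorem \ref{main1}, Corollary \ref{formula}]\label{intro1}
There is a square root $\vartheta$ of the dualising sheaf of $Y$ such that $\bM\simeq\cR\otimes^{\bL}_{R^{\loc}}\Gamma(Y,\vartheta)$. If every $(\bar r_v,\bar\chi_v)$ satisfies \eqref{star}, then one can take $\vartheta=\cL$, and
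\[
\bM\simeq\cR\otimes^{\bL}_{R^{\loc}}\widehat{\bigotimes}_{v\mid p}\Eis_{\bar r_v,\bar\chi_v}.
\]
\end{thm}

Thus, under \eqref{star}, the ordinary Hecke eigenspace of a Galois representation is given by an explicit formula in its restrictions at $p$. The global theorem in turn has a purely local consequence.

\begin{thm}[Theorem \ref{main2}]\label{intro2}
For every $K$, $n$, $\bar\rho$ and $\bar\chi$, the complex $\Eis_{\bar\rho,\bar\chi}$ is concentrated in degree $0$, and is a self-dual Cohen--Macaulay module.
\end{thm}

For trivial $\bar\rho$ this gives a vanishing theorem on flag varieties over $\bZ[\frac12]$ (Corollary \ref{flag}). The choice of $\cL$ matters here. For the structure sheaf, Snowden \cite{Sno18} obtained positive results in rank $2$, but Vilonen--Xue \cite{VX15} showed that the relevant vanishing fails in rank $6$.

Theorem \ref{intro1} also computes multiplicities. Let $m$ be the dimension of the space of mod $p$ ordinary eigenforms with eigenvalues $(\bar r,\bar\chi)$.

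\begin{cor}[Corollary \ref{mult}]
We have $m=1$ if and only if, for every $v\mid p$, the scheme of stable flags of type $\bar\chi_v$ in $\bar r_v$ is one reduced point. Under \eqref{star}, $m$ is a product of local factors. If $\bar r_v$ is scalar and $v$ has degree $f$ over $\bQ_p$, its factor is at least $(f+1)^{n(n-1)/2}$, with equality when $f\geq3$ and $p>n(f+1)$.
\end{cor}

For modular curves, multiplicity one fails in the scalar case by Wiese \cite{Wie07}, and the multiplicity is two by Calegari--Geraghty \cite[Section 4]{CG18}. In higher rank, ordinary parts were studied for generic residual representations by Breuil--Herzig \cite{BH15} and Enns \cite{Enn18}. In that case the $\bar\chi_i$ are distinct and $Y$ is affine. Our main interest is in repeated characters, where $Y$ has positive-dimensional projective fibres. Related phenomena in characteristic $0$ were found on eigenvarieties in \cite{HHS24}.

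Let us explain the proofs. The idea of identifying a patched module from its rank and its self-duality is due to Manning \cite{Man21}; see also \cite{Man24}, \cite{FS24}. It is usually carried out by computing the class group of an explicit local deformation ring. No such description of ordinary deformation rings is available in higher rank, so we work on the flag scheme $Y$, which goes back to Geraghty \cite{Ger19}. We show that $Y$ is a local complete intersection with $\omega_Y\simeq\cL^{\otimes2}$, and that its irreducible components are regular in codimension $2$. For this we degenerate the cup product to the matrix equation $ab+b'a'=0$, by a choice of weights in the spirit of \cite{AA16}. The self-duality of the patched module then defines a double cover of a large open subset of $Y$. This cover extends to $Y$ by purity, and Theorem \ref{intro1} follows.

Patched modules are Cohen--Macaulay, so a globalisation shows that $H^0(Y,\cL)$ is Cohen--Macaulay. By duality it then splits off from $R\Gamma(Y,\cL)$, with a self-dual complement. An induction on $n$ shows that the complement lives in too few degrees to be self-dual unless it is zero. This gives Theorem \ref{intro2}.

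\begin{rmk}
We expect that one can take $\vartheta=\cL$ without \eqref{star}, but we do not prove it. The possible discrepancy comes from an \'etale double cover of the variety of stable flags in the $\bar r_v$. Minimality of the level is used in an essential way, to ensure that the patched module has rank one. Theorem \ref{intro2} has neither restriction.
\end{rmk}

\subsection*{Convention}
\begin{enumerate}
\item The prime $p$ is odd. The ring $\cO$ is the ring of integers of a sufficiently large finite extension of $\bQ_p$, and $\bF$ is its residue field. Unlabelled products and tensor products of rings are over $\cO$.
\item We write $\varepsilon$ for the cyclotomic character. Uniformisers correspond to geometric Frobenius elements.
\item We put $N=n(n-1)/2$. The upper triangular Borel subgroup is $B\subset\GL_n$, and $\fn\subset\fb\subset\fg$ are the usual Lie algebras, or the associated bundles on $\Fl=\GL_n/B$.
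\end{enumerate}

\section{$\omega_Y\simeq\cL^{\otimes2}$}\label{local}

In this section we fix $K$, $\bar\rho$ and $\bar\chi$. Let $\mu$ be the group of $p$-power roots of unity in $K$. By class field theory, $\Lambda$ is a power series ring in $n$ variables over
\[
\Lambda_0=\cO[[(1+\fm_K)^n]],
\]
and $\Lambda_0$ is a power series ring in $nf$ variables over $\cO[\mu^n]$. Let $A$ be a power series ring over $R_{\bar\rho}\ho\Lambda$ in finitely many, possibly zero, variables. We still write $\pi:Y\to\Spec A$ for the base change of $Y$. Put $d=\dim Y$. For $t\geq1$, let $W_t\subset\Spec\Lambda$ be the closed set where some $t+1$ of the $\chi_i$ coincide. We use the same symbol for its preimages.

\begin{prop}\label{geometry}
\begin{enumerate}
\item The scheme $Y$ is a local complete intersection, flat over $\Lambda_0$, of dimension $d$ at every closed point. If $A=R_{\bar\rho}\ho\Lambda$, then $d=1+n^2+f(N+n)$.
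\item The set $\Sigma\subset Y$ of points at which the fibre of $Y\to\Spec\cO[\mu^n]$ is not regular is closed, of codimension at least $3$.
\item The set $W_t$ has codimension at least $2t$ in $Y$. Its special fibre has codimension at least $2t$ in the special fibre of $Y$.
\item The map $\pi$ is a closed immersion over the complement of $W_1$.
\item The dualising sheaf $\omega_Y$ is isomorphic to $\cL^{\otimes2}$.
\end{enumerate}
\end{prop}

The number $d$ is the dimension predicted by Galois cohomology. So part (1) expresses the classicality of the derived space of flagged representations, in parallel with \cite{BIP23} and \cite{Min23}.

\subsection{An algebraic model}

The group $G_K$ is topologically finitely generated and has $p$-cohomological dimension $2$ \cite[Chapter VII]{NSW08}. A choice of generators $g_1,\dots,g_s$ gives an exact sequence
\[
0\to P\to\cO[[G_K]]^s\to\cO[[G_K]]\to\cO\to0
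\]
with $P$ projective. By the Euler characteristic formula, $\Hom_{G_K}(P,V)$ has dimension $(s-1-f)\dim V$ for every finite $\bF[G_K]$-module $V$. In particular $P$ is finitely generated.

\begin{cons}\label{model}
For a $\Lambda$-algebra $C$, let $\cU_n(C)$ be the set of $\Lambda$-algebra maps from $\Lambda[[G_K]]$ to upper triangular $n\times n$ matrices over $C$, with diagonal $(\chi_1,\dots,\chi_n)$. Suppose the upper left block $V_{n-1}$ is given. The last column then amounts to an $\cO[[G_K]]$-linear map from the augmentation ideal to $V_{n-1}\otimes\chi_n^{-1}$. Therefore $\cU_n$ is the zero scheme, in $\cU_{n-1}\times\bA^{s(n-1)}$, of a section of the vector bundle
\begin{equation}\label{bundle}
\cE_n=\Hom_{\cO[[G_K]]}\bigl(P,\Hom(V_n/V_{n-1},V_{n-1})\bigr)
\end{equation}
of rank $(s-1-f)(n-1)$. Here $\cU_{n-1}$ is taken over $\Lambda$. So $\cU=\cU_n$ is a closed subscheme of $\bA^{sN}_\Lambda$, locally defined by $(s-1-f)N$ equations. When $C$ is finite, this description shows that the points of $\cU(C)$ are continuous representations.

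The group $B$ acts on $\cU$ by conjugation. Put
\[
\cY=\cY_n=\GL_n\times^B\cU,\qquad X=\GL_n^s\times\Spec\Lambda.
\]
Evaluation at the $g_l$ embeds $\cY$ as a closed subscheme of $\Fl\times X$. For $A=R_{\bar\rho}\ho\Lambda$ we have
\[
Y=\cY\times_X\Spec\widehat\cO_{X,\bar\rho}.
\]
Indeed, both sides are closed in $\Fl\times\Spec\widehat\cO_{X,\bar\rho}$ and have the same points in finite local rings. By excellence, $Y\to\cY$ is flat with geometrically regular fibres. The same then holds for every $A$.
\end{cons}

Let $x_0\in\cU(\bF)$ be the split representation $\bigoplus\bar\chi_i$. A regular dominant cocharacter makes $\cO(\cU)$ a non-negatively graded ring, whose degree $0$ part is the local ring $\Lambda$. Hence
\begin{equation}\label{contract}
\text{every non-empty closed $B$-stable subset of $\cU$ contains $x_0$.}
\end{equation}

\begin{proof}[Proof of Proposition \ref{geometry}]
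Locally $\cY$ is the product of $\cU$ and $\bA^N$. So it is enough to prove the analogues of (1), (2) and (3) for $\cU$, with dimension $\dim\Lambda+(f+1)N$. We first work at $x_0$ on the fibre $\bar\cU=\cU\otimes_{\cO[\mu^n]}\bF$.

\textbf{Step 1: the equations at $x_0$.} A tangent vector consists of cocycles $x_{ij}\in Z^1(G_K,\bar\chi_i/\bar\chi_j)$ for $i<j$, and elements $x_{ii}$ of the $(f+1)$-dimensional space
\[
H_0^1=\Hom(K^\times/\mu,\bF)\subset H^1(G_K,\bF).
\]
Obstructions lie in $H^2(G_K,\fn)$. By Tate duality, this space has one basis vector for each pair $i<k$ with $\bar\chi_i=\bar\varepsilon\bar\chi_k$. So $\widehat\cO_{\bar\cU,x_0}$ is the quotient of the power series ring on the tangent space by one series $F_{ik}$ for each such pair. The second order obstruction is the cup square, so we can take
\[
F_{ik}=\sum_{i\leq j\leq k}x_{ij}\cup x_{jk}+(\text{terms of degree}\geq3).
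\]
The number of variables minus the number of equations is $(f+1)(n+N)$.

\textbf{Step 2: degeneration.} Choose independent $u_1,u_2\in H^1_0$ with $u_1$ unramified, and $v_1,v_2\in H^1(G_K,\bar\varepsilon)$ with $u_i\cup v_j=\delta_{ij}$. If $\bar\varepsilon=1$, we also require $u_1\cup u_2=v_1\cup v_2=0$. This is possible: in that case $f\geq2$, the cup product is symplectic, and $H^1_0\cap u_1^\perp$ has dimension at least $f$.

For $i\leq j$ with $\bar\chi_i=\bar\chi_j$, consider the tangent vectors $u_1,u_2$ in position $(i,j)$. For $i<j$ with $\bar\chi_i=\bar\varepsilon\bar\chi_j$, consider cocycles representing $v_1,-v_2$ in position $(i,j)$. Complete these vectors to a basis, in the same way in each diagonal position. Call the corresponding coordinates $a_{ij},a'_{ij}$ and $b_{ij},b'_{ij}$, and call the remaining coordinates \emph{free}. Up to terms involving a free coordinate, the quadratic part of $F_{ik}$ is
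\[
\sum_j\bigl(a_{ij}b_{jk}+b'_{ij}a'_{jk}-b_{ij}a_{jk}-a'_{ij}b'_{jk}\bigr).
\]
Fix an integer $w>3n+1$. Give $a_{ij},b'_{ij}$ the weight $w+j$, give $b_{ij},a'_{ij}$ the weight $w-i$, and give the free coordinates the weight $w+n+1$. The first two displayed terms have weight $2w$, and the last two have weight $2w+k-i$. All other terms of $F_{ik}$ have weight greater than $2w$. So the initial form of $F_{ik}$, that is, its part of lowest weight, is
\[
(ab+b'a')_{ik}.
\]

For a character $\psi$, put $I_\psi=\{i:\bar\chi_i=\bar\varepsilon\psi\}$ and $J_\psi=\{k:\bar\chi_k=\psi\}$. If $\bar\varepsilon=1$, we order their disjoint union by placing each element of $J_\psi$ just before its copy in $I_\psi$. The initial forms indexed by $I_\psi\times J_\psi$ involve $a$ only on $I_\psi$, and $a'$ only on $J_\psi$. So different $\psi$ use disjoint sets of variables. The zero scheme $Q$ of all the initial forms is therefore the product of an affine space and the schemes $Q(I_\psi,J_\psi)$ of Lemma \ref{bilinear}.

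\textbf{Step 3: dimension estimates.} The zero scheme of a set of power series has dimension at most that of the zero scheme of their initial forms. We apply this four times.

First, Lemma \ref{bilinear}(1) shows that $\bar\cU$ has the expected dimension $(f+1)(n+N)$ at $x_0$.

Second, the maximal ideal of $\Lambda_0$ contains elements whose initial forms are the $a'_{ii}$ and $n(f-1)$ free coordinates, because $u_1$ spans the unramified line. These cut out codimension $nf$ in $Q$, by Lemma \ref{bilinear}(1). So the fibre of $\cU$ over the closed point of $\Lambda_0$ also has the expected dimension at $x_0$.

Third, each non-zero maximal minor of the Jacobian matrix of $Q$ is the initial form of the corresponding minor for the $F_{ik}$. By Lemma \ref{bilinear}(2), the singular locus of $\bar\cU$ has codimension at least $3$ at $x_0$.

Fourth, let $i_0<\dots<i_t$ be indices with the same residual character. The ideal of the locus $\chi_{i_0}=\dots=\chi_{i_t}$ contains elements with initial forms
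\[
a_{i_li_l}\quad(l<t),\qquad a'_{i_li_l}\quad(l>0),
\]
as well as $(f-1)t$ elements whose initial forms are independent linear forms in the free coordinates. If $\bar\varepsilon\neq1$, the two displayed families belong to different factors of $Q$, and each cuts out codimension $t$ by Lemma \ref{bilinear}(1). If $\bar\varepsilon=1$, the first family and the linear forms cut out codimension $ft\geq2t$.

\textbf{Step 4: proof of (1), (2) and (3).} By the second estimate, the equations of Construction \ref{model} form a regular sequence at $x_0$ on the closed fibre over $\Lambda_0$. So $\cU$ is a complete intersection and flat over $\Lambda_0$ at $x_0$. By \eqref{contract}, every irreducible component of $\cU$ has the expected codimension. Thus the sections of the bundles \eqref{bundle} are regular everywhere. Flatness also holds everywhere, because the relevant Tor modules are graded $\cO(\cU)$-modules which vanish at $x_0$.

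For a character $\theta:\mu^n\to\cO^\times$, let $\cU_\theta=\cU\otimes_{\cO[\mu^n],\theta}\cO$. It is $\cO$-flat, with special fibre $\bar\cU$. So the locus $\Sigma$ for $\cU$ is the union of the singular loci of $\bar\cU$ and of the $\cU_\theta$, and is closed. Both $\Sigma$ and $W_t$ are $B$-stable, so their codimensions can be computed at $x_0$. There, the dimension of a closed set exceeds that of its special fibre by at most one. The last two estimates now give (2) and (3).

\textbf{Step 5: proof of (4) and (5).} Consider a flag over a local $A$-algebra whose closed point is not in $W_1$. For $j>1$, choose $h_j\in G_K$ such that $\chi_1(h_j)-\chi_j(h_j)$ is a unit. Then $V_1$ is the image of
\[
(h_2-\chi_2(h_2))\cdots(h_n-\chi_n(h_n)).
\]
By induction the flag is unique. So $\pi$ is a proper monomorphism outside $W_1$, which gives (4).

Let $\delta$ be the character of $B$ on $\det\fn$. As a $B$-equivariant line bundle, the relative canonical bundle of $\bA^{sN}_\Lambda$ is $\delta^{-s}$. The section of $\cE_j$ is $B$-equivariant, since changing the splitting of $V_j\to V_j/V_{j-1}$ changes the last column by a coboundary. The bundle $\cE_j$ has an equivariant filtration whose $i$-th graded piece is a free $\Lambda$-module of rank $s-1-f$, twisted by the root $(i,j)$. Adjunction gives $\omega_{\cU/\Lambda}\simeq\delta^{-1-f}$. The line bundle on $\Fl$ attached to $\delta$ is $\omega_{\Fl}$. Hence
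\[
\omega_{\cY/\Lambda}\simeq\omega_{\Fl}\otimes\omega_{\Fl}^{-1-f}\simeq\cL^{\otimes2}.
\]
Since $\Lambda$ is Gorenstein and $\omega_{X/\Lambda}$ is trivial, (5) follows by flat base change.
\end{proof}

\begin{rmk}\label{components}
By (1) and (2), $Y$ is reduced and each $Y_\theta$ is normal. So the irreducible components of $Y$ are the connected components of the $Y_\theta$. They are indexed by a character $\theta$ together with a connected component of the closed fibre $Y_0=Y\otimes_A\bF$. They are disjoint after inverting $p$.
\end{rmk}

\subsection{Self-dual modules of rank one}

Let $Z\subset\Spec A$ be the reduced image of $Y$. For a Cohen--Macaulay $A$-module $M$ of dimension $d$, write $M^\dagger=R\Hom_A(M,\omega_A^\bullet)[-d]$, where $\omega_A^\bullet$ is the normalised dualising complex. This is again a Cohen--Macaulay module.

\begin{prop}\label{recognition}
Let $M$ be a finite $\cO(Z)$-module such that
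\begin{enumerate}
\item $M$ is Cohen--Macaulay of dimension $d$, and flat over $\cO[\mu^n]$;
\item $M$ has rank one at every generic point of $Z$;
\item $M\simeq M^\dagger$.
\end{enumerate}
Then $M\simeq\Gamma(Y,\cL\otimes\eta)$, where $\eta$ is the line bundle attached to a class in $H^1_{\text{\rm\'et}}(Y,\mu_2)=H^1_{\text{\rm\'et}}(Y_0,\mu_2)$. If \eqref{star} holds, then $M\simeq\Gamma(Y,\cL)$.
\end{prop}

\begin{proof}
Put $Y^\circ=Y\setminus(W_1\cup\Sigma)$. By Proposition \ref{geometry}, $\pi$ identifies $Y^\circ$ with an open subscheme of $Z$. Its complements in $Y$ and in $Z$ have dimension at most $d-2$.

The fibres of $Y^\circ$ over $\cO[\mu^n]$ are regular. By (1), the restriction of $M$ to each fibre is maximal Cohen--Macaulay, hence locally free. The fibrewise flatness criterion and (2) show that $M$ restricts to a line bundle $\cM$ on $Y^\circ$. By (3) and Proposition \ref{geometry}(5), we have $\cM^{\otimes2}\simeq\cL^{\otimes2}$. So $\cM\otimes\cL^{-1}$ comes from a $\mu_2$-torsor on $Y^\circ$, which is \'etale as $p$ is odd.

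Let $y\in Y\setminus Y^\circ$. If $y$ has codimension $2$, then it has residue characteristic $0$ and is not in $\Sigma$, by Proposition \ref{geometry}(2) and (3). So $\cO_{Y,y}$ is regular. Otherwise, $\cO_{Y,y}$ is a complete intersection of dimension at least $3$. For local rings of either kind, finite \'etale covers of the punctured spectrum extend uniquely \cite[Expos\'e X, Th\'eor\`eme 3.4]{SGA2}. So the torsor extends to $Y$. Let $\eta$ be its line bundle. Both $M$ and $\cL\otimes\eta$ have depth at least $2$ along the complement of $Y^\circ$. Therefore
\[
M=\Gamma(Y^\circ,\cM)\simeq\Gamma(Y,\cL\otimes\eta).
\]
The identification of the two groups $H^1$ is proper base change.

Under \eqref{star}, Lemma \ref{simply} below shows that the torsor becomes trivial over a finite unramified extension of $\cO$. So $M$ and $\Gamma(Y,\cL)$ become isomorphic over this extension. They are then isomorphic by the Krull--Schmidt theorem.
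\end{proof}

\begin{lem}\label{simply}
If \eqref{star} holds, then $Y_{0,\bar\bF}$ is connected and $H^1_{\text{\rm\'et}}(Y_{0,\bar\bF},\bZ/2)=0$.
\end{lem}

\begin{proof}
If $\bar\rho$ is semisimple, then $Y_{0,\mathrm{red}}$ is the product of the flag varieties of its isotypic parts.

In the other case we use induction on $n$. Consider the map sending a flag to its line $V_1$, in the projective space of lines in $\Hom_{G_K}(\bar\chi_1,\bar\rho)$. Let $\bar\chi_1,\dots,\bar\chi_j$ be the copies of $\bar\chi_1$, and fix one flag $V_\bullet$ of type $\bar\chi$. Every line $\ell$ of character $\bar\chi_1$ lies in $V_j$. Hence $\bar\rho/\ell$ has a flag of type $(\bar\chi_2,\dots,\bar\chi_n)$. So our map is surjective, and by induction its geometric fibres are connected with trivial $H^1$. We conclude by proper base change and the Leray spectral sequence.
\end{proof}

\begin{rmk}\label{products}
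The results of this section also hold for a finite collection $(K_v,\bar\rho_v,\bar\chi_v)$. One replaces the groups and flag varieties by products, the rings by completed tensor products, and $W_t$ by the union of the loci for the various $v$. The proofs are unchanged, since the equations at $x_0$ for different $v$ use disjoint variables. In this setting, the K\"unneth formula and $\cO$-flatness give $\Gamma(Y,\cL)=\widehat\bigotimes_v\Gamma(Y_v,\cL_v)$, and similarly for $R\Gamma$ with the derived tensor product.
\end{rmk}

\section{$\bM\simeq\cR\otimes^{\bL}_{R^{\loc}}\Gamma(Y,\vartheta)$}

We now turn to automorphic forms. Our task is to check the three conditions of Proposition \ref{recognition} for the patched Hida family.

\subsection{Hida's module}\label{setup}

Let $F$ be a CM field with maximal totally real subfield $F^+$. Assume that $F/F^+$ is unramified at all finite places, which forces $[F^+:\bQ]$ to be even. Let $S$ be a finite set of finite places of $F^+$, all split in $F$, containing the set $S_p$ of places above $p$ and one further place $v_1$. For each split place $v$ we choose a place $\tilde v$ above it. Let $n\geq2$, let $\bar r:G_F\to\GL_n(\bF)$ be unramified outside $S$, and write $\bar r_v=\bar r|_{G_{F_{\tilde v}}}$. We assume the following.
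\begin{enumerate}
\item[(H1)] The representation $\bar r$ comes from a regular algebraic conjugate self-dual cuspidal automorphic representation which is either ordinary at $p$, or has potentially diagonalisable Galois representation at $p$.
\item[(H2)] The group $\bar r(G_{F(\zeta_p)})$ is adequate in the sense of \cite{Tho12}.
\item[(H3)] For $v\in S\setminus S_p$ we have $\Hom_{G_{F_{\tilde v}}}(\bar r_v,\bar r_v(1))=0$. Moreover $\bar r_{v_1}$ is unramified, with distinct Frobenius eigenvalues.
\end{enumerate}
By (H3), $\zeta_p\notin F$, and the framed deformation ring at each $v\in S\setminus S_p$ is a power series ring in $n^2$ variables. So all characteristic $0$ lifts of $\bar r_v$ have the same conductor $c_v$ \cite[Lemma 1.3.4]{BLGGT14}, and all lifts of $\bar r_{v_1}$ are unramified.

For each $v\in S_p$, fix $\bar\chi_v$ such that $\bar r_v$ has a flag of type $\bar\chi_v$. We use the notation of Section \ref{local} for this collection, as in Remark \ref{products}. We put $R^{\loc}=\widehat\bigotimes_{v\in S_p}R_{\bar r_v}$, and take $Y$ over $R^{\loc}\ho\Lambda$.

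Let $G=\{g:{}^t\bar gg=1\}$ be the unitary group of the standard hermitian form. It is reductive over $\cO_{F^+}$ and compact at infinity. At a split place we identify it with $\GL_n(F_{\tilde v})$. For a compact open subgroup $U$, let $H(U)$ be the module of $\cO$-valued functions on $G(F^+)\backslash G(\bA_{F^+}^\infty)/U$. For $b\geq1$, let $U_b$ be the level whose component at $v$ is
\begin{itemize}
\item $G(\cO_{F^+_v})$, if $v\notin S$;
\item the matrices which are unipotent upper triangular modulo $\tilde v^b$, if $v\in S_p$;
\item the matrices which are unipotent upper triangular modulo $\tilde v$, if $v=v_1$;
\item the matrices with last row $(0,\dots,0,1)$ modulo $\tilde v^{c_v}$, at the other places of $S$.
\end{itemize}
Because of the component at $v_1$, the finite groups $G(F^+)\cap gU_bg^{-1}$ have order prime to $p$.

We use the spherical Hecke operators at split places outside $S$, and the operators $[U_btU_b]$ for dominant diagonal $t$ at $S_p\cup\{v_1\}$. On the ordinary part, the operators at $v\in S_p$ define a character $(\psi_1,\dots,\psi_n)$ of the diagonal torus. We let $\Lambda$ act by $\chi_i=\varepsilon^{1-i}\psi_i$. Let $\fm$ be the maximal ideal given by $\bar r$, the $\bar\chi_v$, and an ordering of the Frobenius eigenvalues at $v_1$. Hida's module is
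\[
\bM=\varprojlim_b\Hom_\cO(H(U_b)_\fm,\cO).
\]
It is finite free over $\Lambda_0$, and the term of level $b$ is recovered from it by taking coinvariants \cite[Section 2]{Ger19}.

Let $R$ be the universal deformation ring of $\bar r$ for polarised deformations unramified outside $S$, with multiplier $\varepsilon^{1-n}\delta_{F/F^+}^n$ \cite[Section 2]{CHT08}. It acts on $\bM$. Choosing a representative of the universal deformation makes $R$ an $R^{\loc}$-algebra.

\begin{dfn}\label{derived}
By a \emph{derived deformation ring} we mean a derived quotient $\cR$ of $R^{\loc}[[x_1,\dots,x_a]]$ by elements $y_1,\dots,y_h$, such that $\pi_0\cR=R$ as an $R^{\loc}$-algebra and
\[
h-a=n^2|S_p|+[F^+:\bQ]N.
\]
\end{dfn}

Such presentations exist by the obstruction theory of \cite[Section 2]{CHT08}. The ring obtained by the construction of \cite{GV18} is of this form: by Poitou--Tate duality, its tangent complex relative to $R^{\loc}$ lies in two degrees and has Euler characteristic $a-h$. The following theorem holds for every choice of $\cR$.

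\begin{thm}\label{main1}
There is a line bundle $\vartheta$ on $Y$ with $\vartheta^{\otimes2}\simeq\omega_Y$ such that $\Gamma(Y,\vartheta)$ is Cohen--Macaulay and
\[
\bM\simeq R\otimes_{R^{\loc}}\Gamma(Y,\vartheta)\simeq\cR\otimes^{\bL}_{R^{\loc}}\Gamma(Y,\vartheta),
\]
compatibly with the actions of $R$ and $\Lambda$. If \eqref{star} holds at every $v\in S_p$, one can take $\vartheta=\cL$.
\end{thm}

Here $\Gamma(Y,\vartheta)$ is finite over $R^{\loc}$, since on $Y$ each $\chi_i(g)$ is a root of the characteristic polynomial of $g$.

\subsection{Self-duality of the patched module}

We use the Taylor--Wiles sets $Q_k$, $k\geq1$, of \cite[Sections 4--5]{Tho12} and \cite[Section 7]{Tho17}. They consist of split places and have a common cardinality $q$. At $v\in Q_k$, the level $U_{b,k}$ is the kernel of a character of $p$-power order of a standard parahoric subgroup with two blocks. This character factors through the determinant of the second block. Elsewhere $U_{b,k}$ agrees with $U_b$. Let $\Delta_k$ be the product of the cyclic quotients so obtained. One cuts out a summand $H(U_{b,k})_{\fm_k}$ by also localising at the operators attached to the matrices $\operatorname{diag}(1_{n_1},\varpi_{\tilde v}1_j,1_{n_2-j})$. The operator with $j=n_2$ is invertible on this summand.

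\begin{lem}\label{duality}
The module $H(U_{b,k})_{\fm_k}$ is isomorphic to its $\cO$-dual, compatibly with all the above Hecke operators and with $\Delta_k$.
\end{lem}

Dualities of this kind are familiar in Hida theory; see for example \cite{Kre26}. We give a proof in the form needed.

\begin{proof}
Write $U=U_{b,k}$. The automorphism $\iota(g)=\bar g={}^tg^{-1}$ of $G$ is defined over $\cO_{F^+}$. Put $U'=\iota(U)$. Pullback by $\iota$ identifies $H(U)$ with $H(U')$. For diagonal $t$ at a split place, it takes $[UtU]$ to $[U't^{-1}U']$. The pairing on $H(U')$ given by summation, weighted by the inverse orders of the stabilisers, is perfect. The adjoint of $[U't^{-1}U']$ is $[U'tU']$. So the dual of $H(U)$ is $H(U')$, with $[UtU]$ acting as $[U'tU']$. It remains to change the level from $U'$ back to $U$, one place at a time.

At a place where $U_v$ is defined by its last row, $U'_v$ is conjugate to $U_v$ by $\operatorname{diag}(1,\dots,1,\varpi_{\tilde v}^{c_v})$. We use no Hecke operator there.

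Now let $v\in S_p\cup\{v_1\}\cup Q_k$. The groups $U_v$ and $U'_v$ have Iwahori decompositions with respect to the same Levi subgroup, and with the same Levi part $U^0$. All the elements $t$ that we use contract the same unipotent radical, whose points we denote by a superscript $+$. Let $z$ be one of them which is central in the Levi subgroup and strictly contracting, and whose operator is invertible after localisation.

Let $U_1,U_2\in\{U_v,U_v'\}$, and suppose that $tU_1^+t^{-1}\subset U_2^+$ and $t^{-1}U_2^-t\subset U_1^-$. The Iwahori decompositions give
\[
[U_2tU_1]=\sum_{x\in U^0tU^0/U^0}\ \sum_{u\in U_2^+/xU_1^+x^{-1}}ux.
\]
So these operators compose according to the multiplication in the Hecke algebra of the Levi subgroup. For $j$ large, this applies to $[U'_vz^jU_v]$ and $[U_vz^jU'_v]$. These two maps therefore intertwine our Hecke operators, and their composites are $[U_vzU_v]^{2j}$ and $[U'_vzU'_v]^{2j}$. Hence they are isomorphisms after localisation.
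\end{proof}

\begin{prop}\label{patching}
There are a power series ring $A$ over $R^{\loc}\ho\Lambda$, a power series ring $S_\infty$ over $\Lambda_0$, a $\Lambda_0$-algebra map $S_\infty\to A$, and a finite $A$-module $M_\infty$ with the following properties. Write $J\subset S_\infty$ for the ideal of the variables, $Y_\infty$ for the base change of $Y$ to $A$, and $Z_\infty\subset\Spec A$ for its reduced image.
\begin{enumerate}
\item $M_\infty$ is finite free over $S_\infty$, and $\dim S_\infty=\dim Y_\infty$.
\item There are a surjection $A/JA\to R\ho\Lambda$ of $R^{\loc}\ho\Lambda$-algebras and a compatible isomorphism $M_\infty/JM_\infty\simeq\bM$.
\item $M_\infty$ is an $\cO(Z_\infty)$-module.
\item $M_\infty\simeq M_\infty^\dagger$.
\end{enumerate}
\end{prop}

\begin{proof}
Parts (1) and (2) are the output of patching Hida families, as in \cite[Section 4]{Ger19} and \cite[Section 8]{Tho12}. We use framings and unrestricted local rings at all places of $S$, and take the limit along an ultrafilter as in \cite[Section 9]{Sch18}. The ring $S_\infty$ has $n^2|S|$ framing variables and $q$ variables acting through the $\Delta_k$. The ring $A$ has $q-[F^+:\bQ]N$ patching variables, and $n^2$ variables for each $v\in S\setminus S_p$. By Proposition \ref{geometry}(1), both dimensions in (1) are
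\[
1+n[F^+:\bQ]+n^2|S|+q.
\]

For (3), note that an irreducible representation of $\GL_n(F_{\tilde v})$, $v\in S_p$, has at most a line of ordinary vectors. Indeed, the characters in its normalised Jacquet module are among the permutations of one tuple. Ordinarity prescribes distinct valuations for the entries of the tuple, so it holds for at most one permutation. It follows that the algebra generated by the spherical operators and $\Lambda$ on $H(U_{b,k})_{\fm_k}$ is reduced and $\cO$-flat. At each of its characteristic $0$ points, the local Galois representations have flags with graded pieces $\chi_i$ \cite[Theorem 2.4]{Tho15}. The same holds after adding framing variables. So the ideal of $Z_\infty$ kills every module being patched.

For (4), let $D_k$ be the group ring over $\cO$ of the $p$-group of diamond operators of level $U_{k,k}$, at $S_p$ and at $Q_k$. The module $M_k=\Hom_\cO(H(U_{k,k})_{\fm_k},\cO)$ is free over $D_k$. Since $\Hom_\cO(D_k,\cO)\simeq D_k$, Lemma \ref{duality} gives a Hecke-equivariant isomorphism
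\[
M_k\simeq\Hom_{D_k}(M_k,D_k).
\]
Add the framing variables to get $M_k^\square$. For each open ideal $I\subset S_\infty$ and all large $k$, we obtain an $A$-linear isomorphism between $M_k^\square/I$ and its $S_\infty/I$-dual. These isomorphisms are compatible as $I$ varies. In the limit they give $M_\infty\simeq\Hom_{S_\infty}(M_\infty,S_\infty)$. The right hand side is $M_\infty^\dagger$, because $S_\infty$ is Gorenstein and $A/\operatorname{Ann}(M_\infty)$ is finite over it.
\end{proof}

\subsection{The rank of the patched module}

We need two results on automorphic forms.

The first is base change and multiplicity one \cite[Th\'eor\`emes 5.4 and 5.9]{Lab11}. A regular algebraic conjugate self-dual cuspidal representation of $\GL_n(\bA_F)$, unramified at the inert places, comes from a unique automorphic representation of $G$ which is spherical at those places. This representation has multiplicity one.

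The second is the existence of automorphic lifts \cite[Theorem 4.4.1]{BLGGT14}, in the version for adequate image \cite[Theorem A.4.1]{BLGG13}. Choose a lift $\rho_v$ of $\bar r_v$ for each $v\in S$, potentially diagonalisable and of regular weight if $v\in S_p$. Then, under our hypotheses, $\bar r$ has a conjugate self-dual automorphic lift $r$, unramified outside $S$, such that $r_v$ and $\rho_v$ lie on a common component of the potentially crystalline lifting space for each $v\in S_p$.

\begin{prop}\label{rank}
The module $M_\infty$ has rank one at every generic point of $Z_\infty$.
\end{prop}

\begin{proof}
By Proposition \ref{patching}(1) and (3), the support of $M_\infty$ is a union of irreducible components of $Z_\infty$.

Take a component in the support. It is finite over $\Spec S_\infty$ and has the same dimension, so it maps onto a component of $\Spec S_\infty$. Hence it contains a characteristic $0$ point $x$ at which $J$ vanishes and the $\psi_i$ have finite order on units. The fibre of $M_\infty$ at $x$ is dual to an eigenspace of classical forms of some level $U_b$. Their Galois representation is irreducible, so only one automorphic representation contributes, with multiplicity one.

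The local contributions to this eigenspace have dimension at most one. At $S_p$ we saw this in the proof of Proposition \ref{patching}. At $v_1$ the local representation is an unramified principal series with residually distinct parameters, and $\fm$ selects one ordering. At the other places of $S$ it is the uniqueness of newvectors \cite{JPSS81}, as the conductor is $c_v$. By semicontinuity, the generic rank is at most one.

It remains to show that every component is in the support. We may enlarge $\cO$ for this. By Remark \ref{components}, a component of $Y_\infty$ is then given by a component $Y_v'$ of $Y_v$ for each $v\in S_p$. Let $\theta$ be the character attached to $Y'_v$. Choose a characteristic $0$ point $\kappa$ of $\Spec\Lambda_{0,v}$ above $\theta$ at which the $\psi_i$ are pairwise distinct and of finite order on units.

By flatness over $\Lambda_{0,v}$, the generic fibre of $Y'_v$ over $\kappa$ is non-empty, of pure dimension $n^2+[F_{\tilde v}:\bQ_p]N$. The representations it parametrises are ordinary with Hodge--Tate weights $0,\dots,n-1$, hence potentially semistable. Their inertial type is a sum of distinct characters, so they are potentially crystalline. They are potentially diagonalisable by \cite[Lemma 1.4.3]{BLGGT14}. Each of them has a unique flag of weight $\kappa$. The potentially crystalline lifting space is regular, of the same dimension \cite[Theorem 3.3.8]{Kis08}. Since $Y_v\to\Spec R_{\bar r_v}$ is proper, the image of our generic fibre is therefore a union of connected components of that space.

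Choose $\rho_v$ in this image, and choose any lift at the other places of $S$. We obtain an automorphic lift $r$ such that each $r_v$ comes from a point of $Y'_v$ over $\kappa$. By local-global compatibility at $p$ \cite{Car14}, the automorphic representation at $v$ is the principal series attached to the graded pieces of the flag. So it has an ordinary vector with these eigenvalues. It also has the required vectors away from $p$. This gives a point in the support of $\bM$, and hence of $M_\infty$, which lies on the chosen component. The point has characteristic $0$ and is not in $W_1$. By Proposition \ref{geometry}(4) and Remark \ref{components}, it lies on no other component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Propositions \ref{patching} and \ref{rank}, we can apply Proposition \ref{recognition} to $M_\infty$. The schemes $Y_\infty$ and $Y$ have the same closed fibre, so the resulting torsor is pulled back from $Y$. We get a line bundle $\vartheta=\cL\otimes\eta$ on $Y$, which we may take to be $\cL$ under \eqref{star}, such that
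\[
M_\infty\simeq A\otimes_{R^{\loc}\ho\Lambda}E,\qquad E=\Gamma(Y,\vartheta).
\]
In particular $E$ is Cohen--Macaulay. The ring $A$ acts on $\bM=M_\infty/JM_\infty$ through the quotient $R\ho\Lambda$ of $A/JA$. Hence
\[
\bM\simeq(R\ho\Lambda)\otimes_AM_\infty\simeq R\otimes_{R^{\loc}}E.
\]

Finally, $\cR\otimes^{\bL}_{R^{\loc}}E$ is the Koszul complex of $y_1,\dots,y_h$ on $E[[x_1,\dots,x_a]]$. This module is Cohen--Macaulay of dimension
\[
1+n^2|S_p|+[F^+:\bQ](N+n)+a.
\]
Its quotient by the $y_i$ is $\bM$, of dimension $1+n[F^+:\bQ]$. The difference is $h$. So the $y_i$ form a regular sequence on this module, and the Koszul complex has no higher homology.
\end{proof}

\section{$\Eis\simeq H^0(\Eis)$}

We return to a single field $K$, with $A=R_{\bar\rho}\ho\Lambda$.

\begin{thm}\label{main2}
For all $\bar\rho$ and $\bar\chi$, we have $H^i(Y,\cL)=0$ for $i>0$. The module $\Gamma(Y,\cL)$ is Cohen--Macaulay of dimension $1+n^2+f(N+n)$, and is isomorphic to its dual $\Gamma(Y,\cL)^\dagger$.
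\end{thm}

\subsection{Proof of the vanishing theorem}

We use the model $\cY_n\to X$ of Construction \ref{model}. Let $\bP$ be the projective space of hyperplanes, and let
\[
\pi_1:\cY_n\to\bP\times X
\]
record $V_{n-1}$. Let $\cY'$ be the fibre of $\cY_n$ over the standard hyperplane. By equivariance, $\cY_n\to\bP$ is Zariski locally a product with fibre $\cY'$. The scheme $\cY'$ is the zero scheme of a section of $\cE_n$ on $\cY_{n-1}\times\bA^{s(n-1)}$, where $\cY_{n-1}$ is base changed to $\Lambda$. This section is regular, by the proof of Proposition \ref{geometry}. On this space $V_{n-1}$ is trivial, so $\cE_n$ is a direct summand of a trivial bundle. The restriction of $\cL$ to $\cY'$ is the pullback of the bundle $\cL$ of rank $n-1$.

\begin{lem}\label{CM}
The module $\Gamma(Y,\cL)$ is Cohen--Macaulay.
\end{lem}

\begin{proof}
Consider the locus in $X$ where $\Gamma(\cY_n,\cL)$ is not Cohen--Macaulay. It is closed and $\GL_n$-stable, and lies in the image of $\cY_n$. By \eqref{contract}, it is enough to treat $\bar\rho=\bigoplus\bar\chi_i$. The case $n=1$ is clear. We may enlarge $\cO$.

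Suppose first that $p\nmid n$. Since $\bar\rho$ is a sum of characters, it has a potentially diagonalisable lift of regular weight. By \cite[Corollary A.7]{EG14}, in the form used in \cite[Sections 2.1--2.3]{CEG16}, there are $F$, $\bar r$ and $v_1$ satisfying the hypotheses of Subsection \ref{setup}, with $S=S_p\cup\{v_1\}$ and $(F_{\tilde v},\bar r_v)\simeq(K,\bar\rho)$ for all $v\in S_p$. Condition \eqref{star} holds. By Theorem \ref{main1} and Remark \ref{products}, a completed tensor power of the $\cO$-flat module $\Gamma(Y,\cL)$ is Cohen--Macaulay. Depth and dimension are additive in completed tensor products over $\bF$. So $\Gamma(Y,\cL)$ is Cohen--Macaulay.

Suppose now that $p\mid n$. Choose $\bar\chi_{n+1}$ with $\bar\chi_i/\bar\chi_{n+1}\notin\{1,\bar\varepsilon\}$ for all $i\leq n$, and consider $\pi_1$ and $\cY'$ in rank $n+1$. The module $\Gamma(\cY_{n+1},\cL)$ is Cohen--Macaulay by the first case. The hyperplane $V_n$ is determined by the point of $X$, so the support of $\pi_{1*}\cL$ is finite over $X$. Hence $\pi_{1*}\cL$, and with it $\Gamma(\cY',\cL)$, is Cohen--Macaulay.

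The groups $H^2(G_K,\bar\chi_i/\bar\chi_{n+1})$ vanish, so the linear map $\cO^{sn}\to\cE_{n+1}$ defining $\cY'$ is surjective. This map is pulled back from $\Spec\Gamma(\cY_n,\cO)$, onto which $\cY_n$ surjects. So $\cY'$ is the pullback to $\cY_n$ of a vector bundle on that affine scheme. Thus $\Gamma(\cY',\cL)$ is a faithfully flat base change of $\Gamma(\cY_n,\cL)$, and the latter is Cohen--Macaulay.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Put $C=R\Gamma(Y,\cL)$ and $E=H^0(C)$. Write $(-)^\dagger=R\Hom_A(-,\omega_A^\bullet)[-d]$ also for complexes. By Proposition \ref{geometry}(5) and Grothendieck duality, $C\simeq C^\dagger$. In view of Lemma \ref{CM}, it remains to prove that $C=E$. We use induction on $n$, the case $n=1$ being clear.

\textbf{Step 1: splitting.} The composite
\[
E\to C\simeq C^\dagger\to E^\dagger
\]
is a map of Cohen--Macaulay modules of dimension $d$. It is an isomorphism outside $W_1$, and $Z\cap W_1$ has dimension at most $d-2$. So it is an isomorphism. Thus $C\simeq E\oplus C'$, where $C'=\tau^{\geq1}C$. By self-duality, $C'^\dagger$ is also a direct summand of $C$.

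\textbf{Step 2: an upper bound on the degrees.} On $\cY_{n-1}\times\bA^{s(n-1)}$, the sheaf $\cL|_{\cY'}$ has a finite Koszul resolution by direct summands of sums of copies of $\cL$. By induction these have no higher cohomology. Here we pass from $Y$ to $\cY_{n-1}$ using \eqref{contract}. So $H^i(\cY',\cL)=0$, and $R^i\pi_{1*}\cL=0$, for $i>0$.

For $x\in Z$, let $t(x)$ be the dimension of the image of $\pi^{-1}(x)$ in $\bP_{\kappa(x)}$. By the Leray spectral sequence, the localisation $C_x$ lies in degrees at most $t(x)$.

\textbf{Step 3: a lower bound on the codimension.} Suppose that $t=t(x)\geq1$, and let $\rho_x$ be the representation at $x$. Each hyperplane in the image of $\pi^{-1}(x)$ is the kernel of a map $\rho_x\to\chi_n$. So $\dim\Hom(\rho_x,\chi_n)\geq t+1$, and $x\in W_t$. Choose $y\in\pi^{-1}(x)$ whose residue field has transcendence degree at least $t$ over $\kappa(x)$. The dimension formula and Proposition \ref{geometry}(3) give
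\[
\dim\overline{\{x\}}+t\leq\dim\overline{\{y\}}\leq d-2t.
\]
Hence the number $c=d-\dim\overline{\{x\}}$ satisfies $c\geq3t$.

\textbf{Step 4: conclusion.} Suppose $C'\neq0$, and let $x$ be a generic point of its support. Then $C'_x$ has cohomology of finite length. By Step 2, $H^i(C'_x)\neq0$ for some $1\leq i\leq t=t(x)$. By local duality, $H^{c-i}((C'^\dagger)_x)\neq0$. As $C'^\dagger$ is a summand of $C$, Step 2 gives $c-i\leq t$. Therefore $3t\leq c\leq2t$, which is impossible since $t\geq1$.
\end{proof}

\subsection{Consequences}

Theorems \ref{main1} and \ref{main2}, together with Remark \ref{products}, complete the proof of Theorem \ref{intro1}.

\begin{cor}\label{formula}
In the setting of Subsection \ref{setup}, assume \eqref{star} at every $v\in S_p$. Then
\[
\bM\simeq\cR\otimes^{\bL}_{R^{\loc}}\widehat{\bigotimes}_{v\in S_p}\Eis_{\bar r_v,\bar\chi_v}\simeq R\Gamma\bigl(Y\times^{\bL}_{\Spec R^{\loc}}\Spec\cR,\cL\bigr).
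\]
\end{cor}

For the remaining applications, we make $Y$ explicit when $\zeta_p\notin K$ and $\bar\rho$ is trivial. The maximal pro-$p$ quotient of $G_K$ is then free on $f+1$ generators \cite[Theorem 7.5.11]{NSW08}. Subtracting the identity from their images identifies $\Spec A$ with the spectrum of the completed local ring of $(\fg\times\bA^n)^{f+1}$ at the origin of its special fibre. The map $\pi$ becomes the base change of
\begin{equation}\label{springer}
\GL_n\times^B\fb^{f+1}\to(\fg\times\bA^n)^{f+1}.
\end{equation}
In particular, $Y$ is the zero scheme of a regular section of $(\fg/\fn)^{f+1}$ on $\Fl\times\Spec A$. Let $\rho$ denote the half sum of the positive roots, with signs chosen so that $\cO(\rho)=\bigotimes_i(\det V_i)^{-1}$.

\begin{cor}\label{flag}
For all $n\geq1$, $j\geq2$ and $i>0$, we have over $\bZ[\frac12]$
\[
H^i\bigl(\Fl,\ \mathrm{Sym}((\fb^\vee)^{\oplus j})\otimes\cO((j-1)\rho)\bigr)=0.
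\]
\end{cor}

\begin{proof}
For each odd $p$, take $K$ unramified of degree $j-1$. Over $\cO$, the group in question is a finitely generated graded module on the target of \eqref{springer}. Its completion at the origin is $H^i(Y,\cL)=0$. So it vanishes.
\end{proof}

In the setting of Subsection \ref{setup}, let $m=\dim_\bF(\bM\otimes_{R\ho\Lambda}\bF)$ be the multiplicity of $(\bar r,\bar\chi)$ in mod $p$ ordinary forms. Let $m_v$ be the minimal number of generators of $\Eis_{\bar r_v,\bar\chi_v}$ over $R_{\bar r_v}\ho\Lambda_v$.

\begin{cor}\label{mult}
\begin{enumerate}
\item We have $m=1$ if and only if the closed fibre $Y_0$ is $\Spec\bF$.
\item If \eqref{star} holds at every $v\in S_p$, then $m=\prod_vm_v$.
\item Suppose that $\bar r_v$ is scalar, and put $f=[F_{\tilde v}:\bQ_p]$. Then $m_v\geq(f+1)^N$. If $\zeta_p\notin F_{\tilde v}$, equality holds when $f\geq2N-1$, and also when $f\geq3$ and $p\geq(f+1)(n-1)$.
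\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{main1}, $m$ is the minimal number of generators of $\Gamma(Y,\vartheta)$. This gives (2).

For (1), suppose that $Y_0=\Spec\bF$. Then $\pi$ is a closed immersion, so $Y$ is local and $m=1$. Conversely, suppose that a section $\sigma$ generates $\Gamma(Y,\vartheta)$. By Proposition \ref{geometry}(4), its zero locus lies in $W_1$. This has codimension at least $2$, so the zero locus is empty and $\sigma$ trivialises $\vartheta$. Since $\vartheta^{\otimes2}\simeq\cL^{\otimes2}$ is ample, $\pi$ is finite. As $\cO(Y)$ is generated by $1$, the map $\pi$ is a closed immersion.

For (3) we work at $v$, and twist so that $\bar r_v$ is trivial. Then $Y_0=\Fl_\bF$. By Kempf's vanishing theorem, the composite
\[
\Gamma(\Fl_\cO,\cL)\to\Gamma(Y,\cL)\to\Gamma(\Fl_\bF,\cL)
\]
is surjective. Its target has dimension $(f+1)^N$ by Weyl's formula. This proves the inequality.

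If $\zeta_p\notin F_{\tilde v}$, we resolve $\cO_Y$ by the Koszul complex described after \eqref{springer}. Its differentials vanish on $\Fl_\bF$, and $(\fg/\fn)^\vee=\fb$. With Theorem \ref{main2} this gives
\[
m_v=\sum_{j=0}^N\dim H^j\Bigl(\Fl_\bF,\ \bigwedge\nolimits^j(\fb^{\oplus(f+1)})\otimes\cO(f\rho)\Bigr).
\]
We must show that the terms with $j>0$ vanish. The $j$-th bundle is filtered by line bundles $\cO(f\rho-\beta)$, where $\beta$ is a sum of at most $j$ positive roots, each used at most $f+1$ times. If $f\geq2N-1$, then $f\rho-\beta$ pairs to at least $-1$ with every simple coroot. So these line bundles have no higher cohomology \cite[II.4.5, II.5.4]{Jan03}.

In the other case, put $\nu=(f+1)\rho-\beta$. Any two entries of $\nu$ differ by at most $(f+1)(n-1)\leq p$. So Bott's theorem applies \cite[II.5.5]{Jan03}, and cohomology can occur only in the degree $\ell$ equal to the number of pairs $i<k$ with $\nu_i<\nu_k$. For such a pair, either $\beta_i$ or $-\beta_k$ exceeds $(f+1)(k-i)/2$. Hence, if $\beta\neq0$,
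\[
\ell<\frac{2}{f+1}\sum_i|\beta_i|\leq\frac{4j}{f+1}\leq j.
\]
If $\beta=0$, then $\ell=0$. In both cases $H^j$ vanishes for $j>0$.
\end{proof}

\appendix
\section{A lemma on bilinear equations}

Here we prove the statement from linear algebra used in Proposition \ref{geometry}. We work over an algebraically closed field. Let $I\sqcup J$ be a finite totally ordered set. Let $\fa_I$ and $\fa_J$ be the algebras of upper triangular matrices indexed by $I$ and by $J$. Let $\fe$ be the bimodule of $I\times J$ matrices whose $(i,k)$ entry vanishes unless $i<k$. Put
\[
Q=Q(I,J)=\{(a,b,b',a')\in\fa_I\times\fe\times\fe\times\fa_J:\ ab+b'a'=0\}.
\]
Its expected dimension is $e=\dim\fa_I+\dim\fa_J+\dim\fe$.

\begin{lem}\label{bilinear}
\begin{enumerate}
\item Let $I'\subset I$ and $J'\subset J$. The locus in $Q$ where $a_{ii}=0$ for $i\in I'$ and $a'_{kk}=0$ for $k\in J'$ has dimension at most $e-\max(|I'|,|J'|)$. In particular, $Q$ is a complete intersection of dimension $e$.
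\item The scheme $Q$ is smooth outside a closed subset of codimension at least $3$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The fibre of $Q$ over $(a,a')$ is a vector space of dimension $\dim\fe+\dim\fe/(a\fe+\fe a')$. So the dimension of our locus is $\dim\fe+\dim D$, where $D$ is the variety of triples $(a,a',\xi)$ such that $(a,a')$ satisfies the given conditions and $\xi\in\fe^\vee$ kills $a\fe+\fe a'$.

The group $\fa_I^\times\times\fa_J^\times$ acts on $D$, by conjugation on $a$ and $a'$. By row and column reduction, each of its orbits on $\fe^\vee$ contains a form
\[
\xi(x)=\sum_{l=1}^tx_{i_lk_l},
\]
with the $i_l$ distinct and the $k_l$ distinct. In particular there are finitely many orbits. Let $h$ be the number of pairs $(l,j)$ with $j\in I\sqcup J$ and $i_l<j<k_l$. The form $\xi$ kills $a\fe+\fe a'$ exactly when, for all $l$,
\[
a_{i_lj}=0\quad(j\in I,\ i_l\leq j<k_l),\qquad a'_{jk_l}=0\quad(j\in J,\ i_l<j\leq k_l).
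\]
These are $2t+h$ independent conditions. The sets $I'$ and $J'$ impose at least $\max(|I'|,|J'|)-t$ further ones.

The stabiliser of $\xi$ is open in the kernel of the linear map $(a,a')\mapsto(x\mapsto\xi(ax-xa'))$. So the dimension of the orbit is the rank of this map. The map depends only on the $h$ off-diagonal entries displayed above and on the $t$ differences $a_{i_li_l}-a'_{k_lk_l}$. So the orbit has dimension at most $t+h$. Adding up, we get
\[
\dim D\leq\dim\fa_I+\dim\fa_J-\max(|I'|,|J'|).
\]

(2) We use induction on $|I|+|J|$. An element of $I$ larger than all of $J$, or an element of $J$ smaller than all of $I$, contributes only variables which occur in no equation. We discard such elements.

On the open set $a_{ii}\neq0$, the equations in row $i$ determine row $i$ of $b$. Substitute this into the other rows, and make the change of variables
\[
a_{i'j}\mapsto a_{i'j}-a_{i'i}a_{ij}/a_{ii},\qquad b'_{i'j}\mapsto b'_{i'j}-a_{i'i}b'_{ij}/a_{ii}\qquad(i'<i<j).
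\]
This identifies the open set with the product of $Q(I\setminus\{i\},J)$ and a smooth variety. The same argument with columns applies where $a'_{kk}\neq0$. So we need only consider the locus $Q'$ where all diagonal entries of $a$ and $a'$ vanish. By (1), it has codimension at least $\max(|I|,|J|)$. We may therefore assume $|I|,|J|\leq2$.

If $|I|=|J|=1$, then $Q$ is a three-dimensional quadric cone with an isolated singularity. In the other cases, it is enough to find a smooth point of $Q$ on every component of $Q'$ of codimension $2$. A point is smooth if $\fa_Ib+b'\fa_J=\fe$. We number rows and columns from $1$, and put $x=a_{12}$ and $y=a'_{12}$ when these entries exist.
\begin{itemize}
\item Suppose the ordered set has the pattern $IIJ$. Then $Q'$ is defined by $xb_{21}=0$. The point $x=0$, $b={}^t(1,0)$, $b'={}^t(0,1)$ is smooth and lies on both components. The pattern $IJJ$ is symmetric.
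\item Suppose the pattern is $IJIJ$. Then $Q'$ is defined by $xb_{22}+yb'_{11}=0$, so it is irreducible. The point $x=y=0$, $b=1_2$, $b'=0$ is smooth.
\item Suppose the pattern is $IIJJ$. Then $e=10$, and $Q'$ is defined in $\bA^{10}$ by
\[
xb_{21}=yb'_{21}=xb_{22}+yb'_{11}=0.
\]
Its only component of dimension $8$ is $x=y=0$. The point of this component at which $b=b'$ is the antidiagonal permutation matrix is smooth.\qedhere
\end{itemize}
\end{proof}

\end{document}
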